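# Real Opers Have Split Monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** An oper on a compact Riemann surface is *real* if its monodromy is conjugate to its complex conjugate. Etingof, Frenkel and Kazhdan conjectured that the monodromy then lies in the split real form. We prove this for every simple group of adjoint type and every genus at least two. We also extend the transversality theorem of Faltings and Dimakis–Wentworth to all Lie types: the space of opers and its complex conjugate meet transversally, and only at real opers. Transversality comes from the quantum Hitchin system and the geometric Langlands equivalence. It lets us follow a real oper while a curve on the surface is pinched. WKB analysis shows that the oper stays bounded, and the resulting cusp carries a real Borel subalgebra.

## 1 Introduction

In this paper we determine the real form that contains the monodromy of a real oper. Throughout, $X$ is a compact Riemann surface of genus $g\ge2$, and $G$ is a complex simple group of adjoint type with Lie algebra $\mathfrak g$. A bar denotes conjugation with respect to the split real form $G(\mathbb R)$. The $G$-opers on $X$ form an affine space $\mathrm{Op}(X)$ of dimension $N=(g-1)\dim G$ [BD]. An oper $q$ is *real* if its monodromy $\rho_q$ is conjugate to $\overline{\rho_q}$. Real opers are the spectral parameters of the analytic Langlands correspondence of Teschner [Te] and Etingof–Frenkel–Kazhdan [EFK1, EFK2].

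The definition only places the monodromy in some inner form of $G(\mathbb R)$.

**Conjecture 1.1** ([EFK2, Section 1.3]). The monodromy of a real oper is conjugate into $G(\mathbb R)$.

This is known for $\mathrm{PGL}_2$ [Fa1, Go, GKM]. Its analogue for punctured curves is proved in [EFK2], where the regular unipotent local monodromy supplies a real Borel subgroup. A compact curve offers no such element.

**Theorem 1.2** (split monodromy). *Conjecture 1.1 holds for every $G$ and $X$. More generally, if the monodromy of an oper lies in any real form of $G$, then it is conjugate into $G(\mathbb R)$.*

The proof requires us to deform real opers. Let $\mathcal M$ be the complex manifold of conjugacy classes of irreducible representations $\pi_1(X)\to G$ with trivial centralizer. It has dimension $2N$ and contains every $\rho_q$ [BD, Section 3.1].

**Theorem 1.3** (reality and transversality). *If $\rho_q$ is conjugate to $\overline{\rho_{q'}}$, then $q=q'$. At such a point, $\mathrm{Op}(X)\to\mathcal M$ and its complex conjugate are transversal immersions. In particular, the real opers form a closed discrete subset of $\mathrm{Op}(X)$.*

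Transversality at real opers was proved by Faltings [Fa1] in rank one, by Wakabayashi [Wak] for opers induced from the principal $\mathrm{PGL}_2$, and recently by Dimakis and Wentworth [DW] for $\mathrm{SL}_n$. The argument of [DW] uses the fact that a variation of a companion matrix has rank one. That description is not available in types $D$ and $E$.

Let us outline the method. A pair $q,q'$ as in Theorem 1.3 gives a single-valued eigenfunction of the quantum Hitchin system. We prove by Serre duality that it is square integrable, together with its first-order deformations. Integration by parts then gives Theorem 1.3. Deducing reality and transversality from symmetry of the Hamiltonians is the strategy of Mukhin, Tarasov and Varchenko [MTV] for the Gaudin model.

We then stretch a cylinder in $X$ and follow the real oper. If it became large, its semi-classical limits would sweep out a continuum of spectral curves. Reality imposes Bohr–Sommerfeld conditions on their periods, which rule this out. So the oper survives until the cylinder becomes a pair of cusps, where the real form can be read off.

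Section 2 states the results we quote. Section 3 bounds the poles of half-forms on the stack of bundles, and Section 4 proves Theorem 1.3. Section 5 estimates the real structure, and Section 6 contains the WKB analysis. Theorem 1.2 is proved in Section 7, and Section 8 illustrates the argument in rank one. We do not attempt to classify real opers.

## 2 Opers and the quantum Hitchin system

### 2.1 Local form

Fix Chevalley generators, with Borel subalgebra $\mathfrak b$, and a real principal triple $(e,2\check\rho,f)$ with $f$ the sum of the negative generators. Let $e_i$ be a real homogeneous basis of $\ker\operatorname{ad}e$, of degrees $d_i-1$. In a local coordinate an oper is

$$\nabla=d+\phi\,dz,\qquad \phi=f+\sum_i q_i(z)e_i .$$

Up to normalization, the coefficient with $d_i=2$ is a projective connection. The others are $d_i$-differentials.

A real oper has a unique flat antilinear automorphism of its adjoint bundle of the form

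$$\sigma(u)=\operatorname{Ad}(A)\bar u,\qquad A(z)\in G,\qquad \partial A=-\phi A,\quad \bar\partial A=A\bar\phi. \tag{2.1}$$

It is an involution, since the monodromy has trivial centralizer. We call $\sigma$ the *real structure*. Our goal is to show that $\mathfrak g^\sigma$ is split.

### 2.2 Hecke eigensheaves

Let $Y$ be the stack of bundles on $X$ for the simply connected dual group $\check G$. Let $K^{1/2}$ be the Pfaffian square root of its canonical bundle, and let $\mathcal D$ be the sheaf of differential operators on $K^{1/2}$. Tensoring with $K^{1/2}$ identifies ordinary $D$-modules with $\mathcal D$-modules.

In what follows, $\Lambda$ is either $\mathbb C$ or $\mathbb C[\epsilon]/(\epsilon^2)$, with $\bar\epsilon=\epsilon$.

**Theorem 2.1** ([BD]; regularity by [AGKRRV]). *The algebra $\mathcal A=\Gamma(Y,\mathcal D)$ is $\mathbb C[\mathrm{Op}(X)]$, and $\mathcal D$ is flat over it. For a $\Lambda$-point $q\colon\mathcal A\to\Lambda$, the module $\Delta_q=\mathcal D\otimes_{\mathcal A}\Lambda$ is a $\Lambda$-linear Hecke eigensheaf with eigenvalue $\rho_q$. It is regular holonomic, with singular support in the nilpotent cone.*

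**Theorem 2.2** ([FT]). *There are $\mathcal A$-module isomorphisms $H^i(Y,\mathcal D)\cong\Omega^i(\mathrm{Op}(X))$.*

These modules are free. Hence $H^N(Y,\Delta_q)\cong\Lambda$ and $H^0(Y,\Delta_q)=\Lambda s_q$, where $s_q$ is the class of $1$. Both are compatible with reduction modulo $\epsilon$.

**Theorem 2.3** (geometric Langlands equivalence, [GLC]). *The category of $\mathcal D$-modules on $Y$ is equivalent, compatibly with Hecke functors, to that of ind-coherent sheaves with nilpotent singular support on the stack of $G$-local systems. Compact objects correspond to coherent complexes. For a $\Lambda$-point $\rho$ of the irreducible locus, the $\Lambda$-linear eigensheaves with eigenvalue $\rho$ correspond to direct images under $\rho$ of complexes of $\Lambda$-modules.*

Fix a dense open substack $j\colon U\hookrightarrow Y$ of very stable bundles with only central automorphisms. It is a gerbe over a smooth variety, also denoted by $U$, to which all our sheaves descend. We take $U$ affine, with étale coordinates and with $K^{1/2}$ trivial. Then

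$$\Delta_q|_U=K^{1/2}\otimes V_q$$

for a flat bundle $V_q$ with regular singularities.

Transposition $H\mapsto H^t$ of operators on half-forms preserves $\mathcal A$ [EFK1]. Put $q^t(H)=q(H^t)$.

**Lemma 2.4.**

1. *$V_q^*\cong V_{q^t}$.*
2. *If $\rho_q\cong\overline{\rho_{q'}}$ over $\Lambda$, then $V_q\cong\overline{V_{q'}}$ as local systems of $\Lambda$-modules.*
3. *Let $\Lambda=\mathbb C$ and let $\mathcal F$ be compact. Every nonzero morphism $\Delta_q\to\mathcal F$ has nonzero composite with some morphism $\mathcal F\to\Delta_q[2N]$.*

*Proof.* For (1), dualize a finite free resolution of $\Lambda$ over $\mathcal A$.

For $\Lambda=\mathbb C$, Theorem 2.2 gives $\operatorname{End}\Delta_q=\mathbb C$. So $\Delta_q$ corresponds, up to shift, to the skyscraper sheaf at a smooth point with trivial stabilizer of a stack of dimension $2N$. Statement (3) is local Serre duality at this point.

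For (2), conjugate the perverse sheaf of $\Delta_{q'}$. The Satake equivalence is defined over $\mathbb R$ for the split group [MV], so the result is an eigensheaf with eigenvalue $\overline{\rho_{q'}}$. Both it and $\Delta_q$ are perverse and $\Lambda$-flat, and their reductions have only scalar endomorphisms. By Theorem 2.3 and Nakayama's lemma, both correspond to a free $\Lambda$-module of rank one in the same degree. ∎

## 3 Half-forms on the stack of bundles

The next proposition is of the kind conjectured and studied in [BK2, BKP, KP]. The use of rational singularities of Schubert varieties for such convergence questions goes back to [BK1].

Let $S\to Y$ be a smooth chart, with $S$ affine. Assume that it has a nowhere vanishing top form $\mathrm{vol}$ and a trivialization $\kappa$ of $K^{1/2}$. Put $\theta=\mathrm{vol}\otimes\kappa^{-1}$. For a compact set $W\subset S$, integrating $1_W|\theta|^2$ along the fibers gives a nonnegative half-density $F_W$ on $U$.

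**Proposition 3.1.** *$F_W$ is square integrable.*

*Proof.* Let $Z=S\times_YS$, with projections $p,p'$. Then $\eta=p^*\theta\cdot p'^*\theta$ is a top form on $Z$. Up to a constant, $\int F_W^2$ is the integral of $|\eta|^2$ over the preimage of $W\times W$. Embed $Z$ as a dense open set in a smooth $\overline Z$ that is proper over $S\times S$. It suffices to show that $\eta$ has no pole along any prime divisor $E\subset\overline Z\setminus Z$.

*The general arc.* Let $\gamma\colon\operatorname{Spec}k[[t]]\to\overline Z$ be the general arc transversal to $E$. In étale coordinates its coefficients of positive order are indeterminates, and they generate $k$ over $\mathbb C(E)$. The derivations of $k$ over $\mathbb C$ are thus identified with the lattice

$$L=\gamma^*T_{\overline Z}(-\log E).$$

The value of $\eta$ on a basis of $L$ has order $\operatorname{ord}_E\eta+1$.

The arc gives two bundles $\mathcal P,\mathcal P'$ on $X_{k[[t]]}$, identified over $k((t))$. Denote their adjoint bundles by $\mathfrak a,\mathfrak a'$. The modification $\mathcal P'$ is a section over $X_k$ of the affine Grassmannian bundle associated with $\mathcal P$, with $t$ as loop variable. Let $\mathrm{Gr}^\lambda$ be the orbit containing its generic value. We have $\lambda\neq0$, because otherwise the arc would extend to $Z$.

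Choose an equivariant resolution $\widetilde{\mathrm{Gr}}$ of the closure of $\mathrm{Gr}^\lambda$. The section lifts uniquely to the associated $\widetilde{\mathrm{Gr}}$-bundle. Let $\mathcal T$ be the pull-back of the vertical tangent bundle. It is a vector bundle on $X_k$ of rank $\ell=\dim\mathrm{Gr}^\lambda\ge1$.

*Counting deformations.* A derivation of $k$ deforms $\mathcal P$ together with the lifted section. Hence $dp(L)$ lies in the kernel of the obstruction map

$$(p\gamma)^*T_S\longrightarrow H^1(\mathfrak a)\longrightarrow H^1(\mathcal T).$$

Both arrows are onto, the second because $\mathfrak a\to\mathcal T$ is generically onto. So $dp(L)$ has colength at least $h^1(\mathcal T)$.

Put $L_0=\ker(dp|_L)$. An element of $L_0$ leaves $\mathcal P$ fixed and moves the section by an element of $H^0(\mathcal T)$. If this element vanishes, then $\mathcal P'$ is also undeformed. Thus the lattices $L_0$ and $L_1=(p'\gamma)^*T_{S/Y}$, which span the same space, satisfy

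$$\operatorname{length}L_0/(L_0\cap L_1)\le h^0(\mathcal T).$$

Write $\kappa,\kappa'$ for the two pull-backs of $\kappa$. Then $\eta=(\kappa'/\kappa)\,p^*\mathrm{vol}\wedge p'^*(\mathrm{vol}/\kappa^2)$, and the last factor is a unit on $\det L_1$. Therefore

$$\operatorname{ord}_E\eta+1\ge\operatorname{ord}_t(\kappa'/\kappa)-\chi(\mathcal T). \tag{3.1}$$

*Comparing determinants.* The canonical bundle of $Y$ is the determinant of cohomology of the adjoint bundle. For large $n$, this gives

$$2\operatorname{ord}_t(\kappa'/\kappa)=\chi(\mathfrak a/t^n\mathfrak a)-\chi(\mathfrak a'/t^n\mathfrak a)=-\deg\mathrm{Det},$$

where $\mathrm{Det}=\det(\mathfrak a'/t^n\mathfrak a)\otimes\det(\mathfrak a/t^n\mathfrak a)^{-1}$. This line bundle comes from an equivariant one on the Grassmannian.

On $\mathrm{Gr}^\lambda$ the tangent space is $\mathfrak a/(\mathfrak a\cap\mathfrak a')$. The residue of the Killing form identifies its dual with $\mathfrak a'/(\mathfrak a\cap\mathfrak a')$. So $\mathrm{Det}\cong K_{\mathrm{Gr}^\lambda}^{2}$ equivariantly.

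The Schubert variety is normal and Gorenstein with rational singularities, and the complement of $\mathrm{Gr}^\lambda$ has codimension at least two ([Fa2], [Zh, Section 2.1]). The isomorphism therefore extends to a regular map $\mathrm{Det}\to K_{\widetilde{\mathrm{Gr}}}^{2}$. It follows that $\deg\mathrm{Det}\le-2\deg\mathcal T$. By (3.1) and Riemann–Roch,

$$\operatorname{ord}_E\eta+1\ge\deg\mathcal T-\chi(\mathcal T)=(g-1)\ell\ge1. \qquad ∎$$

Choose a smooth projective compactification $\overline U$ of the variety $U$ with simple normal crossing boundary $D$. Apply functorial resolution [Ko] to the closure of the graph in $Y\times\overline U$. We obtain

$$Y\xleftarrow{\ \pi\ }\widetilde Y\xrightarrow{\ \varpi\ }\overline U .$$

Here $\widetilde Y$ is smooth, and $\pi$ is proper, representable and an isomorphism over $U$. The complement of $\tilde j\colon U\hookrightarrow\widetilde Y$ is a normal crossing divisor. Write $K_{\widetilde Y/Y}=\mathcal O(\sum k_EE)$.

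**Corollary 3.2.** *Let $\Omega$ be a local generator of $K_{\overline U}(D)$, regarded as a rational section of $\pi^*K_Y$. On the preimage of its domain, every boundary component $E$ satisfies*

$$\tfrac12\operatorname{ord}_E\Omega>-k_E-1 .$$

*Proof.* Work on a chart, near a general point of $E=\{z=0\}$. The equations $x_i$ of the branches of $D$ through the image point pull back to units times $z^{m_i}$. So a small neighborhood maps into a set $B$ on which $(\log|x_i|)_i$ stays within bounded distance of a ray. The half-density

$$u=1_B\,|\Omega|\Big/\Big(1+\sum_i\big|\log|x_i|\big|\Big)$$

is square integrable. By Proposition 3.1 and the Cauchy–Schwarz inequality, $u|\theta|^2$ is locally integrable on $S$. Hence $|z|^{2k_E+\operatorname{ord}_E\Omega}/\big|\log|z|\big|$ is integrable near $0$, and the exponent exceeds $-2$. ∎

## 4 Reality and transversality

### 4.1 Behavior of the generator at the boundary

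Near $D$, express a meromorphic section of $K^{1/2}\otimes V_q$ in terms of $\Omega^{1/2}$ and a multivalued flat frame. Its components are sums of powers and logarithms of the boundary coordinates, with holomorphic coefficients.

Let $\mathcal L_q^{\ge}$ consist of the sections whose exponents all have nonnegative real part, and $\mathcal L_q^{>}$ of those with positive real part. These Deligne lattices are vector bundles on $\overline U$, and their formation is exact in the flat bundle. Lemma 2.4(1) gives

$$(\mathcal L_q^{\ge})^*\otimes K_{\overline U}\cong\mathcal L_{q^t}^{>}. \tag{4.1}$$

**Proposition 4.1.** *For every $\Lambda$-point $q$, the generator $s_q$ is a section of $\mathcal L_q^{>}$.*

*Proof.* *Step 1: a comparison map.* For a regular connection on the complement of a normal crossing divisor, the $!$-extension is induced from the logarithmic lattice of sections of order $>-1$ (cf. [Sa, Section 3]). In particular, this lattice maps canonically to the $!$-extension. Corollary 3.2 therefore gives an $\mathcal O$-linear map

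$$\varpi^*\mathcal L_q^{\ge}\longrightarrow\pi^*K^{1/2}\otimes K_{\widetilde Y/Y}\otimes\tilde j_!V_q \tag{4.2}$$

extending the identity of $U$.

For any $D$-module $M$ on $\widetilde Y$ there is a natural map $R\pi_*(K_{\widetilde Y/Y}\otimes M)\to\pi_+M$. Since $\pi$ is proper, $\pi_+\tilde j_!=j_!$. Composing with adjunction, we obtain

$$\alpha\colon R\Gamma(\overline U,\mathcal L_q^{\ge})\longrightarrow R\Gamma(Y,j_!j^*\Delta_q)\longrightarrow R\Gamma(Y,\Delta_q).$$

It is injective on $H^0$, being the identity over $U$. Thus

$$H^0(\overline U,\mathcal L_q^{>})\subset\Lambda s_q. \tag{4.3}$$

*Step 2: the class of a point.* Let $\Lambda=\mathbb C$. Choose a very general $P\in U$, so that $\varpi$ is smooth on every stratum of $\widetilde Y$ along $\varpi^{-1}(P)$. Let $\delta_P=\mathcal H^N_P(K^{1/2})$ be the delta module, with a generator $\delta$ killed by the maximal ideal. Put $\mathcal F=j_!\delta_P$. This object is compact.

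Apply local cohomology along $P$ and $\varpi^{-1}(P)$ to (4.2). Near this fiber, $\widetilde Y$ with its boundary is locally a product over $U$. So the local cohomology of $\tilde j_!V_q$ is the $!$-extension of its restriction to $U$. Its direct image, twisted by $K^{1/2}$, is $\mathcal F\otimes(V_q)_P[-N]$. The natural map from this complex to $\Delta_q$ is evaluation, under the identification

$$(V_q)_P=\operatorname{Hom}(\mathcal F,\Delta_q[N]).$$

Consequently, the composite of $H^N_P(\mathcal L_q^\ge)\to H^N(\overline U,\mathcal L_q^\ge)$ with $\alpha$ factors as

$$\delta_P\otimes(V_q)_P\longrightarrow H^0(Y,\mathcal F)\otimes(V_q)_P\longrightarrow H^N(Y,\Delta_q).$$

The connection $V_q$ is trivial on the formal neighborhood of $P$, so the first arrow is the identity on the factor $(V_q)_P$. It sends $\delta\otimes c$ to $\tilde\delta\otimes c$, where $\tilde\delta\in H^0(Y,\mathcal F)=\operatorname{Hom}(\mathcal D,\mathcal F)$ extends $\delta$. Hence the image of $H^N(\alpha)$ contains $c\circ\tilde\delta$ for every $c\colon\mathcal F\to\Delta_q[N]$.

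*Step 3: non-vanishing.* Let $H_1,\dots,H_N$ be free generators of $\mathcal A$. The Koszul resolution for the elements $H_i-q(H_i)$ gives a morphism $\Delta_q\to\mathcal D[N]$. Its composite with $\tilde\delta[N]$ restricts on $U$ to the class of $\delta$ in

$$\delta_P\Big/\sum_i(H_i-q(H_i))\delta_P .$$

This class is nonzero, since it pairs nontrivially with a local solution of the transposed system that does not vanish at $P$. By Lemma 2.4(3), some $c$ has $c\circ\tilde\delta\ne0$. Thus $H^N(\alpha)\neq0$.

*Step 4: duality.* Now let $\Lambda$ be either ring. Reduction modulo $\epsilon$ is onto on the top cohomology $H^N(\overline U,\mathcal L_q^\ge)$. By Step 3, this module maps onto $H^N(Y,\Delta_q)\cong\Lambda$, so it is faithful. By (4.1) and Serre duality, $H^0(\overline U,\mathcal L^>_{q^t})$ is faithful too. By (4.3) it equals $\Lambda s_{q^t}$. Finally, replace $q$ by $q^t$. ∎

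### 4.2 Integration by parts

**Proposition 4.2.** *If two $\Lambda$-points satisfy $\rho_q\cong\overline{\rho_{q'}}$, then $q=q'$.*

*Proof.* Lemma 2.4 gives a perfect flat pairing between $V_{q^t}$ and $\overline{V_{q'}}$. As in [Te, EFK1], form the $\Lambda$-valued half-density

$$\psi=\langle s_{q^t},\overline{s_{q'}}\rangle$$

on $U$. Its reduction $\psi_0$ modulo $\epsilon$ is nonzero, because the derivatives of the two sections span the two bundles.

For $H\in\mathcal A$ we have $H^t\psi=q(H)\psi$ and $H\bar\psi=q'(H)\bar\psi$. Hence

$$(q(H)-q'(H))\,\psi\bar\psi=d\beta, \tag{4.4}$$

where $\beta$ is a form of type $(N-1,N)$. It is bilinear in the holomorphic derivatives of $\psi$ and $\bar\psi$, with algebraic coefficients.

Use logarithmic frames near $D$. By Proposition 4.1 and single-valuedness, $\psi$ is a finite sum of terms

$$x^a\bar x^b(\log|x|)^m\cdot(\text{smooth function}).$$

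Here $a,b,m$ are multi-indices for the boundary coordinates, $a-b$ is integral, and $\operatorname{Re}a_i,\operatorname{Re}b_i>0$. So $\psi\bar\psi$ is integrable. The form $\beta$ has an expansion of the same shape in which only $\operatorname{Re}b_i>0$ is guaranteed.

Let $h$ be the squared norm of the canonical section of $\mathcal O(D)$ in a smooth metric. For large $\operatorname{Re}\zeta$, Stokes' theorem gives

$$\int h^\zeta d\beta=-\zeta\int h^\zeta\,\partial\log h\wedge\beta .$$

In one variable, the distribution $x^a\bar x^b|dx/x|^2$ has poles only where both $a$ and $b$ are nonpositive integers. Thus both integrals continue holomorphically to a half-plane containing $\zeta=0$. We conclude that $\int d\beta=0$.

The integral $\int\psi\bar\psi$ is a unit of $\Lambda$, since its reduction is $\int|\psi_0|^2>0$. Now (4.4) gives $q(H)=q'(H)$. ∎

*Proof of Theorem 1.3.* The case $\Lambda=\mathbb C$ is the first assertion. Let $a,a'$ be tangent vectors at a real oper with $d\rho(a)=\overline{d\rho(a')}$. The case of dual numbers gives $a=a'$. The pair $(ia,-ia')$ satisfies the same equation, so also $a=-a'$. Hence $a=a'=0$. Since $\dim\mathcal M=2N$, we have transversal immersions. Real opers are therefore isolated, and reality is a closed condition. ∎

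## 5 Stretching a cylinder

Choose a closed annulus in $X$ around a non-separating simple curve. Give it a coordinate $z=x+i\vartheta$, with $0\le x\le T_0$ and $\vartheta\in\mathbb R/2\pi\mathbb Z$, extending across the boundary. For $T\ge T_0$, let $X_T$ be obtained by lengthening the cylinder to $0\le x\le T$. In the limit $X_\infty$ it is replaced by two half-infinite cylinders. Put $r=\min(x,T-x)$ on the cylinder and $r=0$ elsewhere.

Cover the complement of the open cylinder by the interiors of finitely many fixed closed coordinate discs. Define

$$\|q\|=\max|q_i|^{1/d_i},$$

where the maximum is over all $i$, these discs and the cylinder. On the cylinder it is attained at the boundary.

The gauge transformation $\hbar^{\check\rho}$ puts the oper in the form

$$\nabla=d+\frac1\hbar\Big(f+\sum_ib_ie_i\Big)dz,\qquad b_i=\hbar^{d_i}q_i. \tag{5.1}$$

This is the $\hbar$-connection form of an oper, whose semi-classical limit is a Hitchin spectral curve; see Dumitrescu–Mulase [DM, Section 3] for $\mathrm{SL}_n$. We call the frames in (5.1) *$\hbar$-frames*. Their transition functions converge as $\hbar\to0$.

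**Lemma 5.1** (polynomial bound). *There is a constant $C$, independent of $T$, with the following property. If $\hbar$ is small and $q$ is a real oper on $X_T$ with $\|q\|\le1/\hbar$, then in the $\hbar$-frames*

$$\|\sigma(z)\|\le C\big((1+r)/\hbar\big)^C .$$

*Proof.* Lift $A$ in (2.1) locally to the simply connected group. Let $v_i$ and $\ell_i$ be highest weight vectors of the fundamental representation $V_{\omega_i}$ and of its dual. Put

$$\Phi_i=\langle\ell_i,Av_i\rangle .$$

Then $|\Phi_i|\,|dz|^{-m_i}$ is globally defined, where $m_i=\langle\omega_i,2\check\rho\rangle>0$. Pairings of this kind occur in [EFK2] as conjectural Hecke eigenvalues.

*The functions $\Phi_i$ control $A$.* For opers with uniformly bounded coefficients on the unit disc, we claim that

$$\|A(0)\|_{V_{\omega_i}}\le C\sup_{|z|\le1/2}|\Phi_i|. \tag{5.2}$$

Write $A=\Psi A(0)\overline\Psi^{-1}$, with $\Psi'=-\phi\Psi$ and $\Psi(0)=1$. A flat Borel reduction is generically opposite to the oper reduction (cf. [Fr]). Indeed, if it stays in the Bruhat cell of $w$, then a Borel conjugate of $\phi$ lies in $\mathfrak b+w\mathfrak b$. All its negative simple root components are nonzero, so $w$ is the longest element.

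If (5.2) fails, normalize $A(0)$ and pass to a limit. We get an oper and a nonzero endomorphism $A_*$ such that

$$\langle\ell_i,\Psi(z)A_*\overline{\Psi(z')}^{-1}v_i\rangle=0$$

for $z=z'$, and hence for all $z,z'$. Both $A_*$ and its transpose preserve the closed cones of highest weight vectors. Choose $\ell$ in the dual cone with $\ell A_*\ne0$. By generic opposition, $A_*\overline{\Psi(z')}^{-1}v_i$ pairs nontrivially with $\ell$ for some $z'$. It is then a nonzero vector of the cone. Generic opposition in the variable $z$ gives a contradiction. This proves (5.2), and also shows that $\Phi_i\not\equiv0$.

*The maximum principle controls $\Phi_i$.* The vector $v_i\wedge fv_i$ is a highest weight vector of weight $2\omega_i-\alpha_i$. So (2.1) yields the Toda equations (cf. [LS])

$$\Phi_i\,\partial\bar\partial\Phi_i-\partial\Phi_i\,\bar\partial\Phi_i=c_i\prod_{j\ne i}\Phi_j^{-\langle\alpha_i,\check\alpha_j\rangle},$$

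with universal constants $c_i$.

Let $\varrho|dz|$ be the hyperbolic metric, so that $\partial\bar\partial\log\varrho=\varrho^2/4$. Let $M_i$ be the maximum of $\log(|\Phi_i|\varrho^{m_i})$ on $X_T$. At a point where it is attained, the Toda equation gives

$$\frac{m_i}{4}\le|c_i|\exp\Big(-\sum_j\langle\alpha_i,\check\alpha_j\rangle M_j\Big).$$

The inverse Cartan matrix has nonnegative entries. Therefore $M_i\le C$, that is, $|\Phi_i|\le C\varrho^{-m_i}$.

Finally, $\varrho\ge c/(1+r)$ uniformly in $T$. On the fixed discs this follows from convergence to the hyperbolic metric of $X_\infty$. On the cylinder, the maximum principle shows that $\varrho$ dominates the complete metric of a cylinder lengthened at both ends by a large fixed amount. Applying (5.2) on discs of radius $\hbar$, in the coordinate $z/\hbar$, finishes the proof. ∎

## 6 WKB analysis of a path of real opers

In this section $q(T)$, for $T_0\le T<T_*\le\infty$, is a continuous path of real opers on $X_T$. We prove that $\|q(T)\|$ is bounded.

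### 6.1 Spectral curves and their periods

Consider the tuples $b=(\hbar^{d_i}q_i(T))$ with $\|b\|\le1$. We measure distances between them by the supremum over the fixed discs. By Montel's theorem they form a relatively compact set. On the cylinder, $b=b^0+O(e^{-r})$, where $b^0$ is the constant Laurent coefficient.

As $\hbar\to0$ and $T\to T_*$, the limits lie in the finite-dimensional space $\mathcal B$ of tuples of holomorphic $d_i$-differentials on $X_{T_*}$. When $T_*=\infty$, these are required to have the same finite limit $b^0$ at both ends. Convergence on the fixed discs implies locally uniform convergence on $X_{T_*}$, and convergence of $b^0$ and $\|b\|$.

Put $a_b=\operatorname{ad}(f+\sum b_ie_i)$, and let $\chi(b)$ be the characteristic polynomial of $a_b\,dz$. The map $\chi$ is finite on $\mathcal B$, because it is weighted homogeneous and $a_b$ is nilpotent only for $b=0$.

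Fix $b_0\in\mathcal B$. Let $\Sigma$ be the normalization of the reduced curve defined by $\chi(b_0)$ in $T^*X_{T_*}$. It may be disconnected. Let $\lambda$ be the tautological form on it. Let $\Sigma^\circ$ be the part over the points where the number of distinct eigenvalues is maximal.

**Periods.** For $b$ near $b_0$, add up the eigenvalues of $a_b\,dz$ that are near a given sheet, with multiplicity. This defines a form $\lambda_b$ on any fixed compact part of $\Sigma^\circ$. For a cycle $c$ in $\Sigma^\circ$, set

$$P_c(b)=\operatorname{Im}\int_c\lambda_b .$$

For a rescaled oper we compute this in fixed charts; the dependence on charts is $O(\hbar^2)$. If $T_*<\infty$, we transport $c$ to nearby $X_T$ by stretching the cylinder.

**Periods through the cylinder.** Suppose $T_*=\infty$. Let $\nu_k$ be the distinct eigenvalues of $a_{b_0^0}$. For a real vector $c=(c_k)$, set

$$Q_c(b)=\sum_kc_k\operatorname{Im}\big(\text{sum of the eigenvalues of }a_{b^0}\text{ near }\nu_k\big).$$

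Fix points $z^\pm$ far out on the two ends, with $\vartheta=0$. Let $Z_k^\pm$ be the sum of the points of $\Sigma^\circ$ over $z^\pm$ whose eigenvalue is near $\nu_k$. Call $c$ *admissible* if $\sum c_k(Z_k^+-Z_k^-)$ has degree zero on every component of $\Sigma^\circ$, so that it bounds a chain there. This is a rational linear condition. The residue theorem for $\lambda$ shows that $(\operatorname{Im}\nu_k)$ is admissible.

**Lemma 6.1** (periods are local coordinates). *The variety $\chi(\mathcal B)$ has a finite filtration by closed subvarieties, with smooth successive differences, such that the following holds. Near any $\chi(b_0)$, finitely many of the $P_c$ and the admissible $Q_c$ separate the points of the stratum containing $\chi(b_0)$.*

*Proof.* By generic smoothness and Noetherian induction, choose the strata so that the compactified curves $\Sigma$ form smooth families on them. We also require constant multiplicities of sheets, constant ramification at the ends, and constant multiplicities of the $\nu_k$.

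A tangent vector to a stratum gives a variation $\dot\lambda$. It is the contraction of the symplectic form with the normal variation of $\Sigma$. Thus it is holomorphic on $\Sigma$. At each end it has at most a simple pole, with residue a nonzero integer multiple of the corresponding $\dot\nu_k$.

Suppose all $\dot P_c$ and all admissible $\dot Q_c$ vanish. Differentiating the residue relations shows that $c=(\operatorname{Im}\dot\nu_k)$ is admissible. For this $c$, the number $\dot Q_c$ is a positive combination of the $(\operatorname{Im}\dot\nu_k)^2$, so these vanish. Loops around the ends give $\operatorname{Re}\dot\nu_k=0$.

Now $\dot\lambda$ is holomorphic on the compactified curve and has real periods. Hence it is zero, and so is the tangent vector. The period map is therefore an immersion. ∎

### 6.2 The Bohr–Sommerfeld condition

**Lemma 6.2.** *Fix $b_0\in\mathcal B$ and a cycle or admissible vector $c$. There are a neighborhood $\mathcal N$ of $b_0$ and a constant $C$ with the following property. Let $\hbar$ be small, and let $I$ be an interval whose left endpoint is sufficiently near $T_*$. Suppose $b(T)=(\hbar^{d_i}q_i(T))$ lies in $\mathcal N$ and has norm at most one for all $T\in I$. Then, on $I$:*

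- *for a cycle, $P_c(b(T))$ varies by at most $C\hbar$;*
- *for an admissible vector, $T\,Q_c(b(T))$ varies by at most $C$.*

*Proof.* We may assume that $c$ is integral. For an admissible vector, take the segment across the cylinder between $z^+$ and $z^-$, labeled by $\nu_k$, with multiplicity $c_k$. Close up these segments by a fixed chain in $\Sigma^\circ$. In either case, divide the part in $\Sigma^\circ$ into finitely many short arcs.

Around each arc, and on the long middle part of the cylinder, $a_b$ is as close as we like to a constant matrix. Let $\mu_j$ be the distinct eigenvalues of that matrix.

*Block diagonalization.* Fix a large integer $M$. First block diagonalize $a_b$ according to the $\mu_j$. Then remove the off-diagonal terms of the connection successively by gauge transformations $1+\hbar^kY_k$. Each $Y_k$ solves an invertible Sylvester equation, as in the classical splitting procedure [Was].

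This gives a holomorphic decomposition $\bigoplus E_j$ of the adjoint bundle, depending continuously on $T$. All corrections involve derivatives of $a_b$, which are $O(e^{-r})$. Hence the off-diagonal blocks of $\nabla$ are $O(\hbar^Me^{-r})$. The connection induced on $\det E_j$ is

$$d+\hbar^{-1}\lambda_{b,j}+O(e^{-r}), \tag{6.1}$$

where $\lambda_{b,j}$ is the sum of the eigenvalues of $a_b\,dz$ near $\mu_j\,dz$.

*The real structure nearly preserves the blocks.* For $i\ne j$, choose a unit complex number $v$ with $\operatorname{Re}v(\mu_i-\mu_j)>0$. Flatness gives a linear differential equation for the block $\sigma_{ij}$ in the direction $v$. Its homogeneous part is $\hbar^{-1}$ times a small perturbation of a constant operator with eigenvalue $-v\mu_i+\overline{v\mu_j}$. It therefore contracts at a rate at least $c_0/\hbar$, with $c_0>0$. The inhomogeneous part is $O(\hbar^Me^{-r}\|\sigma\|)$.

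Integrate along a segment ending at $z$. Take it of small fixed length near the short arcs, and of length $r/2$ on the universal cover of the cylinder. Lemma 5.1 gives

$$\sigma_{ij}=O(\hbar^{M-C}e^{-r/3}),$$

with the exponent $C$ independent of $M$.

Since $\sigma^2=1$, each $\sigma_{jj}$ is invertible, and its inverse also obeys a polynomial bound. For large $M$, the induced antilinear automorphism of $\det E_j$ has logarithmic covariant derivative $O(\hbar e^{-r/4})$. This is integrable across the cylinder, uniformly in $T$.

At a junction, apply the same contraction argument to the identity map between the two decompositions. Its blocks between non-corresponding eigenvalues are $O(\hbar^M)$. Projection therefore identifies corresponding determinant lines, compatibly with the antilinear maps up to a factor $1+O(\hbar)$. At $z^\pm$, it identifies the line labeled by $\nu_k$ with the tensor product of the lines of the points of $Z_k^\pm$.

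*Holonomy.* Parallel transport in these lines now defines a number $\mathrm{Hol}(T)\in\mathbb C^*$. It commutes with an antilinear map up to a factor $1+O(\hbar)$. Hence

$$\arg\mathrm{Hol}(T)\in\pi\mathbb Z+O(\hbar).$$

A continuous branch of the argument thus varies by $O(\hbar)$ on $I$.

The junction determinants stay near fixed nonzero constants. By (6.1), a continuous branch of $-\hbar\arg\mathrm{Hol}(T)$ equals $P_c(b(T))+O(\hbar)$ for a cycle. For an admissible vector it equals $TQ_c(b(T))+O(1)$. ∎

### 6.3 Compactness

**Proposition 6.3.** *The norm $\|q(T)\|$ is bounded on $[T_0,T_*)$.*

*Proof.* Suppose not. Choose $T_n\to T_*$ with

$$\hbar_n^{-1}:=\|q(T_n)\|=\max_{T\le T_n}\|q(T)\|\longrightarrow\infty .$$

Let $b_n(T)$ be the path rescaled by $\hbar_n$.

*Claim.* Let $I_n\subset[T_0,T_n]$ be closed intervals with $\inf I_n\to T_*$. Suppose that the arcs $b_n(I_n)$ converge in the Hausdorff sense to $\mathcal C\subset\mathcal B$. Then $\mathcal C$ is a point in each of the following cases:

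1. $T_*<\infty$;
2. $T_*=\infty$ and $\sup I_n/\inf I_n\to1$;
3. $T_*=\infty$ and $a_{b^0}$ has real eigenvalues for every $b\in\mathcal C$.

Suppose that $\mathcal C$ is not a point. Take the smallest member of the filtration of Lemma 6.1 containing $\chi(\mathcal C)$, and choose $b_0\in\mathcal C$ over its open stratum. Take a small ball about $b_0$ that does not contain $\mathcal C$. Follow the arcs from points tending to $b_0$ until they first reach its boundary. A subsequential limit is a continuum $\mathcal C'\ni b_0$, which is not a point and lies over a single stratum.

By Lemma 6.2, the finitely many $P_c$ of Lemma 6.1 are constant on $\mathcal C'$. The $Q_c$ are constant too: by Lemma 6.2 in case 2, and because they vanish in case 3. So $\chi$ is constant on $\mathcal C'$. Its fibers are finite, which is a contradiction. This proves the Claim.

Choose $S_n\to T_*$ so slowly that $S_n\le T_n$ and $b_n(S_n)\to0$. A Hausdorff limit $\mathcal C$ of the arcs $b_n([S_n,T_n])$ contains $0$ and a point of norm one. This contradicts the Claim when $T_*<\infty$. When $T_*=\infty$, it remains to verify the hypothesis of case 3.

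Let $b=\lim b_n(T_n')$ with $S_n\le T'_n\le T_n$, and fix $\tau_1\in(0,1)$. By case 2, the paths $\tau\mapsto b_n(\tau T_n')$ are equicontinuous on $[\tau_1,1]$. A subsequence converges uniformly to a continuous path $b(\tau)$ with $b(1)=b$. Let $w(\tau)$ be the Euclidean norm of the vector of imaginary parts of the eigenvalues of $a_{b(\tau)^0}$, counted with multiplicity.

Fix $\tau_0$, and apply Lemma 6.2 at $b(\tau_0)$ with $c_k=\operatorname{Im}\nu_k$. Dividing by $T'_n$ shows that $\tau Q_c(b(\tau))$ is constant near $\tau_0$. By Cauchy–Schwarz,

$$\tau_0w(\tau_0)^2=\tau Q_c(b(\tau))\le w(\tau_0)\,\tau w(\tau).$$

So the continuous nonnegative function $\tau w(\tau)$ has a local minimum at every point. The set where it attains its maximum is then open and closed, and the function is constant. Hence $w(1)=\tau_1w(\tau_1)\le C\tau_1$, with $C$ depending only on $\mathfrak g$. Letting $\tau_1\to0$ gives $w(1)=0$. This is case 3. ∎

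## 7 The real form at a cusp

The next lemma extends the observation of [EFK2] on regular unipotent monodromy. In our situation the local monodromy need not be regular, and the growth of the real structure supplies the missing information.

**Lemma 7.1.** *Let $d+\phi\,dz$ be an oper on the half-cylinder $x>0$ with bounded coefficients. Suppose it has a real structure with $\|\sigma(z)\|\le C(1+x)^C$. Then $\sigma$ preserves a Borel subalgebra.*

*Proof.* The coefficients are holomorphic in $e^{-z}$. The limit $\phi_0$ lies in the Kostant slice, so it is a regular element. Write its Jordan decomposition as $\phi_0=y+n$.

By the normal form at a regular singularity [BV], a holomorphic gauge transformation tending to $1$ brings the connection form to

$$\Big(\phi_0+\sum_{k>0}\phi_ke^{-kz}\Big)dz,\qquad [y,\phi_k]=k\phi_k .$$

The element $n'=n+\sum\phi_k$ is nilpotent. The flat sections of the adjoint bundle are

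$$e^{-z\operatorname{ad}y}\,e^{-z\operatorname{ad}n'}u,\qquad u\in\mathfrak g .$$

Those of at most polynomial growth along a ray form a parabolic subalgebra $\mathfrak p$. It is the sum of the eigenspaces of $\operatorname{ad}y$ whose eigenvalues have nonnegative real part. The bound on $\sigma$ shows that it preserves $\mathfrak p$.

Thus $\sigma$ acts on the Levi quotient $\mathfrak l$, which we identify with the sum of the eigenspaces with purely imaginary eigenvalues. The monodromy acts on $\mathfrak l$ as $\exp(-2\pi i\operatorname{ad}\phi_0)$. The operator $-2\pi i\operatorname{ad}\phi_0|_{\mathfrak l}$ is its unique logarithm with real eigenvalues, so it commutes with $\sigma$.

The projection $\xi$ of $i\phi_0$ to $[\mathfrak l,\mathfrak l]$ is therefore fixed by $\sigma$. It is regular and has real eigenvalues. Its semisimple part defines a $\sigma$-stable parabolic subalgebra of $\mathfrak l$. In the Levi factor of this parabolic, its nilpotent part is a $\sigma$-fixed regular nilpotent. The unique Borel subalgebra containing that nilpotent is $\sigma$-stable. Its inverse image in $\mathfrak p$ is a $\sigma$-stable Borel subalgebra of $\mathfrak g$. ∎

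*Proof of Theorem 1.2.* Let $q$ be a real oper on $X=X_{T_0}$. Apply the implicit function theorem to the equation $\rho_{q}=\overline{\rho_{q'}}$ for pairs of opers on $X_T$. By Theorem 1.3, $q$ extends locally and uniquely to a continuous path of real opers $q(T)$. Let $[T_0,T_*)$ be the maximal interval of existence.

The path is bounded by Proposition 6.3. If $T_*$ were finite, a subsequence would converge to a real oper on $X_{T_*}$. Local existence and uniqueness there would extend the path. Hence $T_*=\infty$.

The real structure is unique and locally bounded, so it varies continuously with $T$. Nearby antilinear involutions of a semisimple Lie algebra are conjugate. Thus the isomorphism class of $\mathfrak g^\sigma$ is constant along the path.

Now use Lemma 5.1 with a fixed $\hbar$. Along a subsequence, the opers and their real structures converge locally uniformly on $X_\infty$. The limit has the same real form, and on either end it satisfies the hypotheses of Lemma 7.1. So $\mathfrak g^\sigma$ is quasi-split. By (2.1) it is an inner form of the split form, and hence it is split. Diagram automorphisms commute with the bar, so $\sigma$ is conjugate to the bar by an element of $G$. This conjugates the monodromy into $G(\mathbb R)$.

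Finally, suppose that $\rho_q$ lies in an arbitrary real form. The corresponding involution is $u\mapsto\operatorname{Ad}(A)\tau(\bar u)$ for a diagram automorphism $\tau$. Such an automorphism acts on opers, and $\rho_q$ is conjugate to $\overline{\rho_{\tau q}}$. Theorem 1.3 gives $\tau q=q$. So $q$ is real, and the first part applies. ∎

## 8 The example of rank one

For $G=\mathrm{PGL}_2$, an oper is an equation $\psi''=q\psi$. A real structure gives

$$\Phi=|\psi_1|^2\pm|\psi_2|^2,\qquad \Phi\,\partial\bar\partial\Phi-|\partial\Phi|^2=\pm1,$$

for solutions $\psi_1,\psi_2$ of Wronskian one. The plus sign corresponds to the compact form. It is impossible at a maximum of $\varrho|\Phi|$, so in this case the maximum principle of Section 5 already decides the real form.

On a cylinder with constant $q=y^2\ne0$, a bounded solution with the minus sign is

$$\Phi=\frac1{|y|}\sin\big(2x\operatorname{Im}y+2\vartheta\operatorname{Re}y\big).$$

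Its zero set is where the developing map takes real values. A loop around the cylinder crosses it $4|\operatorname{Re}y|$ times, and a segment across the cylinder crosses it about $2T|\operatorname{Im}y|/\pi$ times. Up to constant factors, these are the quantities $P_c$ and $TQ_c$ controlled by Lemma 6.2. Keeping them fixed as $T$ grows forces $\operatorname{Im}y\to0$ and keeps $y$ bounded, as in Proposition 6.3.
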